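\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Af}{\mathbf{A}_{\mathrm f}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
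\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On Hecke-equivariant vector bundles over Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G18 (primary), 14G35, 22E40, 32L10 (secondary)}

\begin{abstract}
We classify the Hecke-equivariant algebraic vector bundles on the connected Shimura variety of an arbitrary simply connected group $G$. Each of them is a direct sum of automorphic vector bundles twisted by representations of $G(\Q)$ with finite image. No connection, metric or boundary condition is assumed. Earlier results in this direction concerned flat bundles, or line bundles on curves. For compact Shimura varieties of simple groups the Hecke operators at two primes already force a bundle to be homogeneous, and we show that one prime need not suffice.
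\end{abstract}

\maketitle

\section{Introduction}

Classical modular forms are sections of line bundles on the tower of modular curves, and Hecke operators act on them because these bundles are equivariant for $\SL_2(\Af)$. More generally, let $G$ be a simply connected semisimple group over $\Q$ with Hermitian symmetric domain $D$, and let $S=\varprojlim\Gamma\backslash D$ be its connected Shimura variety (see section \ref{prelim} for the definitions). Write the compact dual of $D$ as $G_\C/P_x$. Every algebraic representation of the parabolic subgroup $P_x$ gives a $G(\Af)$-equivariant vector bundle on $S$. These are the \emph{automorphic vector bundles} of Harris \cite{Harris} and Milne \cite{Milne88}. They are constructed from the action of $G(\R)$ on $D$, which is not visible on $S$. So one would like to know whether Hecke equivariance alone characterizes them.

To our knowledge this has been answered only for special kinds of bundles. If all $\Q$-simple factors of $G$ have real rank at least two, Margulis superrigidity shows that a \emph{flat} bundle becomes automorphic on a finite cover, as noted by Esnault and Harris \cite{EH}. For \emph{line} bundles on projective curves, Krishnamoorthy \cite{Kr} proved that a correspondence without a core, such as a Hecke correspondence, has only finitely many invariant bundles of degree zero (see also \cite{KS}). The analogous question for cohomology classes is understood: by the work of Blasius, Franke and Grunewald \cite{BFG} and of Borel and Yang \cite{BY}, the real cohomology of the discrete group $G(\Q)$ comes from $G(\R)$.

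In this paper we settle the question for bundles of every rank and for every $G$. We call an algebraic vector bundle on $S$ with a smooth action of $G(\Af)$ a \emph{Hecke bundle}. Let $\Pi$ be the profinite completion of the abstract group $G(\Q)$.

\begin{thm}[Theorem \ref{main}]\label{intro}
Every Hecke bundle is isomorphic to a finite sum $\bigoplus_i\mV_i\otimes\tau_i$, where the $\mV_i$ are automorphic vector bundles and the $\tau_i$ are representations of $G(\Q)$ with finite image. More precisely, the tensor category of Hecke bundles is equivalent to $\Rep(P_x\times\Pi)$. In particular, if $G(\Q)$ has no proper subgroup of finite index, then every Hecke bundle is automorphic.
\end{thm}

The group $\Pi$ is trivial when all $\Q$-simple factors of $G$ are isotropic, since $G(\Q)$ is then generated by unipotent elements \cite{Gille}. This covers modular curves and Hilbert and Siegel modular varieties. For $G=\Sp_{2g}$ the theorem says that every Hecke bundle is associated with the torsor of symplectic frames of the de Rham bundle that respect the Hodge filtration. The twists $\tau_i$ do occur on Shimura curves, at the finite places where the quaternion algebra ramifies. In general $\Pi$ is described by the Margulis--Platonov conjecture, a proof of which is announced in \cite{MP}; we do not use it. Equivariant coherent sheaves are locally free (Lemma \ref{free}), so the theorem classifies these as well.

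The main point is to show that the action of $G(\Q)$ on the pullback of the bundle to $D$ is, up to a finite group, continuous for the real topology. For compact Shimura varieties we do this in section \ref{compact}. There irreducible bundles are handled by the theorem of Uhlenbeck and Yau \cite{UY}, and extensions by a vanishing lemma for cocycles with values in automorphic forms. For non-compact varieties we argue at the cusps, in section \ref{noncompact}. The Hecke operators contract a space of valuations along the boundary, and the fixed point yields a canonical extension of the bundle. A finite covering of $G(\R)$ could still intervene, which would allow fractional weights. We exclude this in section \ref{classification} by means of canonical models.

In section \ref{primes} we discuss how many Hecke operators are needed. If only one prime $p$ is used, the $p$-new forms on a Shimura curve produce equivariant bundles which are not homogeneous.

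\section{Preliminaries}\label{prelim}

\subsection{Shimura varieties and Hecke bundles}
Throughout, $G$ is a simply connected semisimple group over $\Q$ such that no $\Q$-simple factor has a compact group of real points. We assume that its symmetric space $D$ has an invariant complex structure, and we fix one. The group $G(\R)$ is connected, and $G(\Q)$ is dense in $G(\R)$ and in $G(\Af)$. Put $\fg=\Lie G(\R)$.

By a \emph{level} we mean a neat congruence subgroup $\Gamma\subset G(\Q)$. Then $Y_\Gamma=\Gamma\backslash D$ is a smooth open subvariety of a normal projective variety $Y_\Gamma^*$ \cite{BB}. If $\gamma\in G(\Q)$ and $\gamma\Gamma'\gamma^{-1}\subset\Gamma$, then $\gamma$ induces a finite \'etale morphism $Y_{\Gamma'}\to Y_\Gamma$, which extends to the compactifications. The resulting action of $G(\Q)$ on $S=\varprojlim Y_\Gamma$ extends to $G(\Af)$.

For a subgroup $\Lambda\subset G(\Q)$, a \emph{$\Lambda$-bundle} is a holomorphic vector bundle $E$ on $D$ with an action $\iota$ of the abstract group $\Lambda$ by holomorphic bundle automorphisms covering the action on $D$. A \emph{Hecke bundle} is a $G(\Q)$-bundle $E$ together with algebraic structures on the bundles $E_\Gamma=\Gamma\backslash E$ over $Y_\Gamma$, such that all the maps $E_{\Gamma'}\to E_\Gamma$ induced by elements $\gamma$ as above are algebraic. Morphisms of Hecke bundles are equivariant and algebraic. By \'etale descent, a Hecke bundle is the same as a $G(\Af)$-equivariant vector bundle on $S$ which is \emph{smooth}, i.e., which is pulled back from some $Y_\Gamma$ compatibly with the action of the closure of $\Gamma$.

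\begin{lemma}\label{free}
If $\Lambda$ is dense in $G(\R)$, every $\Lambda$-equivariant coherent analytic sheaf on $D$ is locally free.
\end{lemma}
\begin{proof}
The locus where it is not locally free is a proper closed subset stable under $\Lambda$, hence under $G(\R)$. So it is empty.
\end{proof}

\subsection{Automorphic vector bundles}\label{auto}
Fix $x\in D$, with stabilizer $K_\infty\subset G(\R)$, and let $P_x\subset G_\C$ be its stabilizer as a point of the compact dual. Holomorphic vector bundles on $D$ with a continuous action of $G(\R)$ correspond, by taking the fibre at $x$, to finite-dimensional $(\Lie P_x,K_\infty)$-modules \cite{TW}. The nilradical of $\Lie P_x$ shifts the weights of the centre of $K_\infty$, so it acts nilpotently. Hence these modules are exactly the algebraic representations of $P_x$. The corresponding bundles carry functorial algebraic structures which make them Hecke bundles \cite{Harris, Milne88}. They are the automorphic vector bundles.

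A representation $\tau$ of $G(\Q)$ with finite image also gives a Hecke bundle $D\times\tau$, which is algebraic by the Riemann existence theorem. Let $\Rep(P_x\times\Pi)$ be the category of finite-dimensional complex representations that are algebraic on $P_x$ and continuous on $\Pi$. We obtain a tensor functor
\begin{equation}\label{functor}
\Rep(P_x\times\Pi)\longrightarrow\{\text{Hecke bundles}\}.
\end{equation}
It is fully faithful. Indeed, subgroups of finite index in $G(\Q)$ are dense in the connected group $G(\R)$. So $G(\Q)$ is dense in $G(\R)\times\Pi$, and a $G(\Q)$-equivariant map is equivariant for this product.

\subsection{Rigidity theorems}\label{rigidity}
Until the end of section \ref{classification}, $\Lambda$ denotes one of the following groups:
\begin{itemize}
\item[(a)] the group $G(\Q)$;
\item[(b)] if $G$ is $\Q$-simple and anisotropic, the group $G(\Z[1/p\ell])$ for some embedding $G\subset\GL_n$, where $p\neq\ell$ are primes with $G(\Q_p)$ and $G(\Q_\ell)$ non-compact.
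\end{itemize}
In case (b), too, $\Lambda$ is dense in $G(\R)$, by strong approximation. Only case (a) is needed for Theorem \ref{intro}. Let $\wt G$ be the universal covering of $G(\R)$, and write $\wt\Lambda_1$ for the preimage in $\wt G$ of a subgroup $\Lambda_1\subset\Lambda$.

\begin{thm}[Margulis, Borel--Yang]\label{margulis}
Let $\Lambda_1\subset\Lambda$ have finite index.
\begin{itemize}
\item[(i)] Every finite-dimensional complex representation of $\Lambda_1$ agrees on a subgroup of finite index with an algebraic representation of $G$.
\item[(ii)] Every Zariski dense normal subgroup of $\Lambda_1$ has finite index.
\item[(iii)] The abelianizations of $\Lambda_1$ and of $\wt\Lambda_1$ are finite.
\end{itemize}
\end{thm}
\begin{proof}
Parts (i) and (ii) are Theorem B and Theorem 2.6 of \cite[Chapter VIII]{Margulis}, applied to each $\Q$-simple factor. (The set of places there may be infinite.) By (ii), $\Lambda_1^{\rm ab}$ is finite. Put $\pi_1=\pi_1(G(\R))$ and consider the exact sequence
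$$H_2(\Lambda_1,\Z)\to\pi_1\to\wt\Lambda_1^{\rm ab}\to\Lambda_1^{\rm ab}\to0.$$
The real dual of the first arrow is the restriction map
$$\Hom(\pi_1,\R)=H^2_{\rm cont}(G(\R),\R)\to H^2(\Lambda_1,\R).$$
In case (a) this is injective by \cite[Theorem 2.1]{BY}, which states that $H^*_{\rm cont}(G(\R),\R)\cong H^*(G(\Q),\R)$ for $\Q$-simple $G$. In case (b) it is injective because $\Lambda_1$ contains a cocompact lattice. So the first arrow has finite cokernel.
\end{proof}

\subsection{Homogeneous bundles}
Let $E$ be a $\Lambda$-bundle of rank $r$. Write $\mA(E)$ for the group of pairs consisting of an element $g\in G(\R)$ and a holomorphic automorphism of $E$ covering $g$, and write $\pi:\mA(E)\to G(\R)$ for the projection. As $D$ is Stein and contractible, we can fix a holomorphic trivialization of $E$. Elements of $\mA(E)$ then become pairs $(g,J)$ with $J:D\to\GL_r(\C)$ holomorphic, and locally uniform convergence makes $\mA(E)$ a second countable topological group. We write $\iota(\gamma)=(\gamma,J(\gamma,\cdot))$.

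Let $L(E)$ be the closure of $\iota(\Lambda)$ in $\mA(E)$. We call $E$ \emph{homogeneous} if $L(E)$ is a Lie group and $\pi:L(E)\to G(\R)$ is surjective with finite kernel. We say that a subgroup $\Delta\subset\Lambda$ \emph{acts boundedly} if, for every compact $\Omega\subset G(\R)$, the functions $J(\gamma,\cdot)$ with $\gamma\in\Delta\cap\Omega$ are locally uniformly bounded. We shall use the fact that a locally compact extension of a Lie group by a Lie group is a Lie group.

\begin{lemma}\label{montel}
If $\Delta$ acts boundedly, then the closure of $\iota(\Delta)$ is a Lie group which maps properly onto the closure of $\Delta$ in $G(\R)$.
\end{lemma}
\begin{proof}
The inverses $J(\gamma,z)^{-1}=J(\gamma^{-1},\gamma z)$ are also locally uniformly bounded. By Montel's theorem, $\pi$ is proper on the closure of $\iota(\Delta)$. This closure is therefore locally compact and maps onto $\ov\Delta$ with compact kernel.

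Let $(1,J)$ lie in the kernel. Each $J(z)$ lies in a compact group, so it is semisimple with eigenvalues of modulus one. By the open mapping theorem these eigenvalues do not depend on $z$. Thus $J(x)=1$ implies $J=1$. So the kernel embeds in $\GL_r(\C)$ and is a Lie group.
\end{proof}

\begin{lemma}\label{baire}
Let $H\subset G(\R)$ be a closed subgroup acting transitively on $D$, such that $H\cap\Lambda$ is dense in $H$ and normalizes $\Delta$. Suppose that there is a non-empty open set $O\subset D$ such that $\sup_{\gamma\in\Delta\cap\Omega}\|J(\gamma,z)\|<\infty$ for every $z\in O$ and every compact $\Omega$. Then $\Delta$ acts boundedly.
\end{lemma}
\begin{proof}
Fix $\Omega$ and $z_0\in D$. Choose a non-empty relatively compact open set $\Omega_1\subset H$ with $\Omega_1z_0\subset O$, and let $\Omega'$ be the closure of $\Omega_1\Omega\Omega_1^{-1}$. By Baire's theorem the functions $J(\gamma,\cdot)$, $\gamma\in\Delta\cap\Omega'$, are uniformly bounded on a non-empty open subset of $\Omega_1z_0$. This subset contains $\delta z_0$ for some $\delta\in\Lambda\cap\Omega_1$. The identity
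$$J(\gamma,z)=J(\delta,\gamma z)^{-1}J(\delta\gamma\delta^{-1},\delta z)J(\delta,z)$$
now bounds $J(\gamma,z)$ for $\gamma\in\Delta\cap\Omega$ and $z$ near $z_0$.
\end{proof}

\begin{prop}\label{lie}
Suppose that $\iota(\Lambda)$ lies in a closed subgroup $H\subset\mA(E)$ which is a Lie group and maps onto $G(\R)$. If $H$ is connected, or if $H=L(E)$, then $E$ is homogeneous.
\end{prop}
\begin{proof}
The subgroup $\iota^{-1}(H^0)$ has finite index in $\Lambda$. Indeed, if $H=L(E)$, it is normal in $\Lambda$ and dense in $\pi(H^0)=G(\R)$, so Theorem \ref{margulis}(ii) applies.

Let $\fh=\Lie H$. By Theorem \ref{margulis}(i) there are a subgroup $\Lambda_1\subset\iota^{-1}(H^0)$ of finite index and an algebraic representation $\varrho$ of $G$ on $\fh_\C$ with $\Ad\circ\iota=\varrho$ on $\Lambda_1$. Then $\varrho(G(\R))$ lies in the closure of $\Ad(H^0)$. The derived algebra of the Lie algebra of this closure is contained in $\ad\fh$, so $d\varrho(\fg)\subset\ad\fh$. As $\fg$ is semisimple, $d\varrho$ lifts to $\fh$. We get a homomorphism $s:\wt G\to H^0$ with $\Ad\circ s=\varrho$.

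The formula $\psi(\tilde\gamma)=\iota(\gamma)s(\tilde\gamma)^{-1}$ defines a homomorphism from $\wt\Lambda_1$ to the centre of $H^0$. In particular $\pi\circ s$ agrees with the covering map $\wt G\to G(\R)$ up to the finite centre of $G(\R)$ on a dense subgroup, so it equals the covering map. By Theorem \ref{margulis}(iii), $\psi$ has finite image. Hence $s(\pi_1)$ is finite, and $s(\wt G)$ is a closed subgroup which is a finite covering of $G(\R)$. It contains $\iota(\Lambda_2)$ for a subgroup $\Lambda_2\subset\Lambda$ of finite index. The closure of $\iota(\Lambda_2)$ maps onto $G(\R)$, so it equals $s(\wt G)$. Thus $s(\wt G)$ is a subgroup of finite index in $L(E)$.
\end{proof}

\section{Homogeneity in the compact case}\label{compact}

This section treats the case where the varieties $Y_\Gamma$ are projective. Here algebraic structures play no role, and the result is as follows.

\begin{thm}\label{thmcompact}
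Suppose that $G$ is $\Q$-simple and anisotropic, and let $\Lambda$ be as in section \ref{rigidity}. Then every $\Lambda$-bundle is homogeneous.
\end{thm}

We use only levels contained in $\Lambda$, and we give each $Y_\Gamma$ the Bergman metric. We divide slopes of coherent sheaves by the volume of $Y_\Gamma$. They are then unchanged by pullback to a smaller level and by translation by $\Lambda$. Call a non-zero $\Lambda$-bundle \emph{irreducible} if it has no proper non-zero $\Lambda$-stable subbundle.

\begin{lemma}\label{poly}
If $E$ is irreducible, then for some level $\Gamma$ the bundle $E_\Gamma$ is a direct sum of stable bundles of equal slope.
\end{lemma}
\begin{proof}
Let $\mu$ be the maximal slope of a non-zero subsheaf of $E_\Gamma$. It is independent of $\Gamma$, because the maximal destabilizing subsheaf on a Galois cover is unique and therefore descends. Among the non-zero saturated subsheaves of slope $\mu$, at all levels, choose one of minimal rank and call it $\mF$. It is reflexive, and it is stable at every level where it is defined. The same holds for its translates by $\Lambda$.

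Choose a maximal family of translates $\gamma_1\mF,\dots,\gamma_m\mF$ whose sum is direct, and let $\mF'$ be the saturation of the sum. Its slope is $\mu$. For every $\gamma\in\Lambda$ we have $\gamma\mF\cap\mF'\neq0$. If the image of $\gamma\mF$ in $E/\mF'$ were non-zero, it would have slope $>\mu$ by stability, and so would $\mF'+\gamma\mF$. This is impossible, so $\mF'$ contains all translates of $\mF$. It is therefore $\Lambda$-stable, and $\mF'=E$ by Lemma \ref{free} and irreducibility.

The inclusion $\bigoplus\gamma_i\mF\subset E$ is now one of reflexive sheaves of the same rank and slope. It is an isomorphism outside codimension two, hence everywhere.
\end{proof}

\begin{lemma}\label{irred}
Irreducible $\Lambda$-bundles are homogeneous.
\end{lemma}
\begin{proof}
A direct sum of stable bundles of equal slope on a compact K\"ahler manifold has a Hermite--Einstein metric \cite{UY}, and any two such metrics have the same Chern connection \cite{Kobayashi}. Let $h$ be such a metric on the bundle $E_\Gamma$ of Lemma \ref{poly}, pulled back to $D$, and let $\nabla$ be its Chern connection. For $\gamma\in\Lambda$, both $h$ and $\iota(\gamma)^*h$ are Hermite--Einstein metrics at level $\Gamma\cap\gamma^{-1}\Gamma\gamma$. So $\iota(\gamma)$ preserves $\nabla$, and $\iota(\gamma)^*h=h(b_\gamma\,\cdot,b_\gamma\,\cdot)$ for a parallel positive self-adjoint automorphism $b_\gamma$.

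Let $H\subset\mA(E)$ be the closed subgroup preserving $\nabla$. An element $(g,J)$ of $H$ is recovered continuously from $(g,J(x))$ by parallel transport. So $H$ is homeomorphic to a closed subset of $G(\R)\times\GL_r(\C)$, and the subgroup of $H$ preserving $h$ maps properly to $G(\R)$. This subgroup contains all the elements $\iota(\gamma)b_\gamma^{-1}$, so it maps onto $G(\R)$. The kernel of $H\to G(\R)$ is the group of units of the finite-dimensional complex algebra of parallel endomorphisms, which is connected. Hence $H$ is a connected Lie group, and Proposition \ref{lie} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcompact}]
By Lemma \ref{irred} and induction on the rank, we may assume that there is an exact sequence of $\Lambda$-bundles
$$0\to E'\to E\to E''\to0$$
with $E'$ and $E''$ homogeneous. The group $L'=L(E'\oplus E'')$ is closed in the fibre product of $L(E')$ and $L(E'')$ over $G(\R)$, so it is a finite covering of $G(\R)$, possibly disconnected. It acts on $D$ with compact stabilizers. Hence $\mH=\Hom(E'',E')$ has an $L'$-invariant Hermitian metric.

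Fix a level $\Gamma$ and a $\Gamma$-invariant $C^\infty$ splitting $s:E''\to E$. Then $\beta=\bar\partial s$ is a $\bar\partial$-closed $(0,1)$-form with values in $\mH$. By Hodge theory on $Y_\Gamma$ we can choose $s$ so that $\beta$ is harmonic. For $\gamma\in\Lambda$, the section $c(\gamma)=\gamma s-s$ of $\mH$ is invariant under $\Gamma\cap\gamma\Gamma\gamma^{-1}$. At that level the form $\bar\partial c(\gamma)=\gamma\beta-\beta$ is both exact and harmonic, so it vanishes. Thus $\beta$ is $\Lambda$-invariant, and $c$ is a cocycle of $\Lambda$, zero on $\Gamma$, with values in
$$V=\varinjlim_{\Gamma'}H^0(Y_{\Gamma'},\mH_{\Gamma'}).$$

The next lemma is a degree one, coherent counterpart of the results of \cite{BFG}. Its proof uses a familiar device for cocycles on product groups (cf.\ \cite{Shalom}).

\begin{lemma}\label{vanish}
Every cocycle $c:\Lambda\to V$ which vanishes on a level is a coboundary.
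\end{lemma}
\begin{proof}
The Petersson product, divided by the volume, is a $\Lambda$-invariant inner product on $V$. Let $V_0\subset V$ consist of the sections fixed by $L'^0$. It is finite-dimensional, and $\Lambda$ acts on it through a finite quotient. So $H^1(\Lambda,V_0)=0$ by Theorem \ref{margulis}(iii), and we may assume that $c$ takes values in $V_1=V_0^\perp$.

Let $p,\ell$ be as in section \ref{rigidity}(b); in case (a) choose any two such primes. By strong approximation the closure of $\Lambda$ in $G(\Af)$ has the form $G(\Q_p)\times\mG$ with $G(\Q_\ell)\subset\mG$. The action on $V_1$ extends to an admissible representation of this group. The cocycle extends to a locally constant one which vanishes on a compact open subgroup $K_p\times K^p$.

A vector of $V$ fixed by $G(\Q_p)$ is fixed by a congruence subgroup of $G(\Z[1/p])$. That subgroup is dense in $G(\R)$, so its closure in $L'$ contains $L'^0$, and the vector lies in $V_0$. The same applies to $\ell$. Hence
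\begin{equation}\label{noinv}
V_1^{G(\Q_p)}=V_1^{\mG}=0.
\end{equation}

Choose a compact union of double cosets of $K_p$ which generates $G(\Q_p)$, and let $dg$ be the Haar measure on this set, normalized to have mass one. Put $T=\int g\,dg$. If $Tv=v$, then $v$ is fixed by $G(\Q_p)$, by strict convexity of the norm. So $T-1$ is injective on $V_1^{K_p}$. This space is a union of finite-dimensional $T$-stable subspaces, so $T-1$ is bijective on it.

For $g\in G(\Q_p)$ and $g'\in\mG$, the relation $gg'=g'g$ gives
\begin{equation}\label{commute}
(g-1)c(g')=(g'-1)c(g).
\end{equation}
In particular $c(g')\in V_1^{K_p}$. The vector $\int c(g)\,dg$ is also fixed by $K_p$, so it equals $(T-1)v$ for some $v\in V_1^{K_p}$. Integrating \eqref{commute} we obtain $(T-1)c(g')=(T-1)(g'-1)v$, and therefore $c(g')=(g'-1)v$. After subtracting the coboundary of $v$, the cocycle vanishes on $\mG$. By \eqref{commute} and \eqref{noinv} it then vanishes on $G(\Q_p)$ as well.
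\end{proof}

By Lemma \ref{vanish} we can make $s$ invariant under $\Lambda$ by adding a holomorphic section of $\mH$. This does not change $\beta$. Now $s$ identifies $E$ with $E'\oplus E''$ as a $C^\infty$ bundle with $\Lambda$-action, and the holomorphic structure of $E$ becomes
$$\begin{pmatrix}\bar\partial_{E'}&\beta\\0&\bar\partial_{E''}\end{pmatrix}.$$
By continuity $\beta$ is $L'$-invariant. So the action of $L'$ on $E'\oplus E''$ is holomorphic for the structure of $E$. This identifies $L'$ with $L(E)$.
\end{proof}

\section{Homogeneity in the non-compact case}\label{noncompact}

We now turn to Shimura varieties with cusps, and take $\Lambda=G(\Q)$. We shall prove the following.

\begin{thm}\label{thmnoncompact}
Suppose that $G$ is $\Q$-simple and isotropic. Then every Hecke bundle $E$ is homogeneous.
\end{thm}

Most of the work goes into showing that the unipotent radical of a rational parabolic subgroup acts continuously.

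\subsection{Coordinates at a cusp}\label{cusp}
Let $P\subset G$ be a maximal proper parabolic $\Q$-subgroup, $N$ its unipotent radical and $U$ the centre of $N$. We recall the associated realization of $D$ as a Siegel domain (\cite[Chapter III]{AMRT}, \cite[Chapter III]{Satake}). It has the form
$$D=\{(u,v,t)\in U(\C)\times\C^k\times B \;:\; \operatorname{Im}u-h_t(v)\in\mathcal C\}.$$
Here $B$ is the boundary component of $P$, the set $\mathcal C\subset U(\R)$ is an open convex cone, and $h_t:\C^k\to U(\R)$ is a real quadratic map depending continuously on $t$.

The group $N(\R)$ preserves $t$ and $\operatorname{Im}u-h_t(v)$. For fixed $t$, an element $g\in N(\R)$ acts by $(u,v)\mapsto(u+l_g(v),v+v_g)$ with $l_g$ holomorphic. The map $g\mapsto v_g$ identifies $N(\R)/U(\R)$ with $\C^k$, and $U(\R)$ acts by translating $u$. There is a $\Q$-cocharacter $y\mapsto a_y$ of $P$ such that $\Lie N=\fv\oplus\fu$, where $\fv$ has weight $1$ and $\fu=\Lie U$ has weight $2$. The coordinates can be chosen so that $a_y(u,v,t)=(y^2u,yv,t)$.

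Fix a level $\Gamma$. Choose rational lattices $\fv_\Z$ and $\fu_\Z$ with $[\fv_\Z,\fv_\Z]\subset2\fu_\Z$, so small that the group $N_\Z=\exp(\fv_\Z\oplus\fu_\Z)$ lies in $\Gamma$. Put $U_\Z=\exp\fu_\Z$. With $n$ running over the positive integers, we have
\begin{equation}\label{lattice}
a_nN_\Z a_n^{-1}\subset N_\Z,\qquad N(\Q)=\bigcup_n a_n^{-1}N_\Z a_n.
\end{equation}
Choose a basis $\xi_1,\dots,\xi_d$ of $U_\Z$ contained in $\mathcal C$. (Complete a primitive vector $\xi_1\in\mathcal C$ to a basis, and add large multiples of $\xi_1$ to the other vectors.) Write $u_j$ and $h_{t,j}$ for the coordinates of $u$ and $h_t$ in this basis. Let $O\subset D$ be the open set where $\operatorname{Im}u_j>h_{t,j}(v)$ for all $j$.

Now fix $t\in B$, and let $O_t$ be the fibre of $O$ over $t$. Put $q_j=e^{2\pi iu_j}$ and
$$\rho(q,v)=\max_j|q_j|e^{2\pi h_{t,j}(v)},\qquad W=\{(q,v)\in\C^d\times\C^k:\rho(q,v)<1\}.$$
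Let $Z_j\subset W$ be the irreducible divisor $q_j=0$, let $Z=\sum Z_j$, and let $W_0=\bigcap Z_j\cong\C^k$. Then $W^\circ=W\setminus Z$ equals $U_\Z\backslash O_t$. The action of $N(\R)$ extends to $W$ and preserves $\rho$ and each $Z_j$. For $c<1$ the set $\{\rho\le c\}$ is compact modulo $N_\Z$. The element $a_n$ induces the map
$$\phi_n:W\to W,\qquad\phi_n(q,v)=(q_1^{n^2},\dots,q_d^{n^2},nv).$$
It is finite and flat, it is the quotient map by $n^{-2}U_\Z/U_\Z$, and $\rho\circ\phi_n=\rho^{n^2}$.

The restriction of $E$ to $O_t$ descends to a bundle $E^\circ$ on $W^\circ$. It carries an action of $N(\Q)$ and isomorphisms $E^\circ\cong\phi_n^*E^\circ$ given by $\iota(a_n)$. For a section $s$ and $g\in N(\Q)$ we write $g^*s=\iota(g)^{-1}\circ s\circ g$ and $\phi_n^*s=\iota(a_n)^{-1}\circ s\circ\phi_n$. The operators $\phi_n^*$ commute with each other, and
\begin{equation}\label{rel}
g^*\phi_n^*=\phi_n^*(a_nga_n^{-1})^*.
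\end{equation}

\subsection{Extension across the boundary}
For $G=\SL_2$ the next lemma is a regularity statement for commuting Mahler equations, of the kind studied by Sch\"afke and Singer \cite{SS}.

\begin{lemma}\label{extend}
The bundle $E^\circ$ extends to a holomorphic vector bundle $\ov E$ on $W$, in such a way that the action of $N(\Q)$ and the isomorphisms $E^\circ\cong\phi_n^*E^\circ$ extend to $\ov E$.
\end{lemma}
\begin{proof}
\emph{Step 1: meromorphic sections.} By Borel's theorem \cite{Borel}, a holomorphic map from the complement of a normal crossings divisor to $Y_\Gamma$ extends to a holomorphic map to $Y_\Gamma^*$. So the natural map $W^\circ\to Y_\Gamma$ extends to an $N_\Z$-invariant map $f:W\to Y_\Gamma^*$. Extend $E_\Gamma$ to a coherent algebraic sheaf on $Y_\Gamma^*$, and let $\mF$ be the double dual of its pullback by $f$. This is an $N_\Z$-equivariant extension of $E^\circ$.

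Let $\mK$ be the field of meromorphic functions on $W$, and let $M$ be the $\mK$-vector space of meromorphic sections of $\mF$. A rational frame of $E_\Gamma$ which is a frame near some point of $f(W^\circ)$ pulls back to a basis of $M$. So $\dim_\mK M$ is the rank $r$ of $E$.

The level $\Gamma'=\Gamma\cap a_n^{-1}\Gamma a_n$ contains $N_\Z$. The maps $f$ and $f\circ\phi_n$ are the composites of a holomorphic map $W\to Y_{\Gamma'}^*$ with the two maps $Y^*_{\Gamma'}\to Y^*_\Gamma$ induced by $1$ and by $a_n$. The isomorphism $\iota(a_n)$ between the two pullbacks of $E_\Gamma$ to $Y_{\Gamma'}$ is algebraic. Hence $E^\circ\cong\phi_n^*E^\circ$ is meromorphic along $Z$, and $\phi_n^*$ is a semilinear endomorphism of $M$ taking bases to bases. It follows that
\begin{equation}\label{isotypic}
M=\bigoplus_{0\le\alpha_1,\dots,\alpha_d<n^2}q^\alpha\phi_n^*M.
\end{equation}
By \eqref{lattice}, \eqref{rel} and \eqref{isotypic}, the whole group $N(\Q)$ preserves $M$. By \eqref{rel}, the group $n^{-2}U_\Z/U_\Z$ fixes $\phi_n^*M$ pointwise, so \eqref{isotypic} is the decomposition of $M$ into its eigenspaces.

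\emph{Step 2: an invariant valuation.} Fix $j$. Let $\ord$ be the order along $Z_j$, with valuation ring $R_j\subset\mK$. By a valuation on $M$ we mean a function $w:M\to\R\cup\{\infty\}$, finite away from $0$, such that
$$w(bs)=\ord(b)+w(s)\quad(b\in\mK),\qquad w(s+s')\ge\min(w(s),w(s')).$$
A basis of $M$ defines a valuation, namely the minimal order of the coordinates. Any two of these differ by a bounded function on $M\setminus\{0\}$. Let $\mN$ be the set of all valuations at bounded distance from these. With the supremum distance, it is a complete metric space.

Put $g_*w=w\circ g^*$ and $\Phi_nw=n^{-2}w\circ\phi_n^*$. Since $g^*$ and $\phi_n^*$ take bases to bases, these operations preserve $\mN$. The first defines an isometric action of $N(\Q)$, and $\Phi_n$ is $n^{-2}$-Lipschitz. So $\Phi_2$ has a unique fixed point $w\in\mN$. Every $\Phi_n$ commutes with $\Phi_2$ and hence fixes $w$.

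We claim that $N(\Q)$ fixes $w$. Let $\delta(g)$ be the distance from $w$ to $g_*w$. This function is symmetric and subadditive. By \eqref{rel} we have $\Phi_ng_*=(a_nga_n^{-1})_*\Phi_n$, so
$$\delta(a_ng a_n^{-1})\le n^{-2}\delta(g).$$
If $g\in\exp\fv_\Q$, then $a_nga_n^{-1}=g^n$, and $g=g^3g^{-2}$ gives $\delta(g)\le(\frac19+\frac14)\delta(g)$. If $g\in U(\Q)$, then $a_nga_n^{-1}=g^{n^2}$, and $g=g^9g^{-4}g^{-4}$ gives $\delta(g)\le(\frac19+\frac12)\delta(g)$. In both cases $\delta(g)=0$. These elements generate $N(\Q)$, which proves the claim.

\emph{Step 3: an invariant lattice.} The projectors onto the summands of \eqref{isotypic} are $\C$-linear combinations of operators preserving $w$. Therefore
\begin{equation}\label{min}
w\Big(\sum_\alpha q^\alpha\phi_n^*s_\alpha\Big)=\min_\alpha\big(\alpha_j+n^2w(s_\alpha)\big).
\end{equation}
Let $\Sigma$ be the image of $w(M\setminus\{0\})$ in $\R/\Z$. Elements whose valuations are distinct modulo $\Z$ are linearly independent, so $\Sigma$ is finite. By \eqref{min} we have $\Sigma\subset n^2\Sigma$, so multiplication by $n^2$ permutes $\Sigma$ for every $n$. The case $n=2$ shows that $\Sigma$ consists of torsion points. Taking for $n$ a common multiple of their orders gives $\Sigma=\{0\}$.

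Let $M_j=\{s\in M:w(s)\ge0\}$. This is a free $R_j$-module of rank $r$, stable under $N(\Q)$, and $\phi_n^*M_j\subset M_j$. If the left side of \eqref{min} is non-negative, then each $w(s_\alpha)$ is greater than $-1$, hence non-negative. So $\phi_n^*M_j$ spans $M_j$ over $R_j$.

\emph{Step 4: the extension.} Let $\mF_j$ be the free $\Oo_W$-module spanned by a basis of $M_j$, inside the sheaf of meromorphic sections of $\mF$. For a large integer $m$, let $\ov E$ be the double dual of the coherent sheaf
$$\bigcap_j\Big(\big(\mF_j\cap\mF(mZ)\big)+\mF(mZ-2mZ_j)\Big).$$
It is a reflexive extension of $E^\circ$ which agrees with $\mF_j$ at the general points of $Z_j$. As $\phi_n$ is flat, $\phi_n^*\ov E$ is also reflexive. By Step 3, the action of each $g\in N(\Q)$ and the isomorphisms $E^\circ\cong\phi_n^*E^\circ$ extend to isomorphisms outside codimension two. By reflexivity they extend everywhere.

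It remains to see that $\ov E$ is locally free. Let $\mI$ be its $r$-th Fitting ideal, whose zero set $Z'\subset Z$ is the locus where $\ov E$ is not locally free. Fitting ideals commute with pullback, so $\mI$ is $N(\Q)$-stable and $\phi_n^{-1}\mI\cdot\Oo_W=\mI$.

Suppose that $Z'$ meets $W_0$. The orbits of $N(\Q)$ in $W_0$ are dense, so $W_0\subset Z'$ and $\mI\subset(q_1,\dots,q_d)$. Then $\mI\subset(q_1^{n^2},\dots,q_d^{n^2})$ for all $n$, so the stalks of $\mI$ along $W_0$ vanish. This contradicts $Z'\subset Z$. Hence $Z'\cap W_0=\emptyset$, and by compactness modulo $N_\Z$ the function $\rho$ has a positive lower bound on $Z'$. But $\phi_n(Z')\subset Z'$, and $\rho(\phi_nz)\to0$ for every $z\in W$. So $Z'$ is empty.
\end{proof}

\subsection{Continuity of the unipotent action}
Let $E_0$ be the restriction of $\ov E$ to $W_0$. The projection $\varpi:W\to W_0$, $(q,v)\mapsto(0,v)$, commutes with $N(\R)$ and with the $\phi_n$. So the operators $g^*$ and $\phi_n^*$ also act on sections of $\varpi^*E_0$, and on sections of $\mH=\Hom(\varpi^*E_0,\ov E)$.

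\begin{lemma}\label{retract}
There is a continuous $N(\Q)$-equivariant isomorphism $\theta:\varpi^*E_0\to\ov E$.
\end{lemma}
\begin{proof}
Using partitions of unity on $N_\Z\backslash W$, choose an $N_\Z$-invariant Hermitian metric on $\mH$ and an $N_\Z$-invariant $C^\infty$ section $\theta_0$ equal to the identity on $W_0$. Let $\Theta$ be the set of continuous $N_\Z$-invariant sections $\theta$ with $\theta-\theta_0=O(\rho)$ as $\rho\to0$. By \eqref{lattice} and \eqref{rel}, each $\phi_n^*$ preserves $\Theta$.

Fix $c<1$. On $\{\rho\le c\}$ the maps $\mH_{\phi_2z}\to\mH_z$ have norm at most some constant $b$, by compactness modulo $N_\Z$. So for $\theta',\theta''\in\Theta$ we have on this set
$$\|(\phi_2^*)^i(\theta'-\theta'')\|\le b'\,b^i\rho^{4^i}\qquad(i\ge0),$$
with $b'$ independent of $i$. Hence $(\phi_2^*)^i\theta_0$ converges to an element $\theta\in\Theta$, which is the only fixed point of $\phi_2^*$ in $\Theta$. By uniqueness, $\phi_n^*\theta=\theta$ for all $n$.

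Given $g\in N(\Q)$, choose $n$ with $a_nga_n^{-1}\in N_\Z$. Then \eqref{rel} gives $g^*\theta=g^*\phi_n^*\theta=\theta$. Finally, $\theta$ is invertible where $\rho$ is small, and hence everywhere, because $\theta=\phi_n^*\theta$.
\end{proof}

\begin{lemma}\label{unip}
The restriction of $\iota$ to $N(\Q)$ extends to a continuous homomorphism $N(\R)\to L(E)$.
\end{lemma}
\begin{proof}
The group $U_\Z$ acts trivially on $E_0$, and by conjugating with the $a_n$ we see that $U(\Q)$ does too. So $E_0$ descends to a bundle $E_A$ on the abelian variety $A=N_\Z\backslash W_0$. The group $A_{\rm tors}=N(\Q)/N_\Z U(\Q)$ acts on $E_A$, covering its action on $A$ by translations.

The automorphisms of $E_A$ covering translations form an algebraic group, namely a scheme of isomorphisms of finite type over $A$ (cf.\ \cite{Brion}). The Zariski closure of $A_{\rm tors}$ in it is a commutative Lie group with finitely many components. The torsion subgroup of such a group is relatively compact. So $A_{\rm tors}$ preserves a Hermitian metric on $E_A$. By Lemma \ref{retract}, $N(\Q)$ preserves a continuous Hermitian metric on $E|_{O_t}$.

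This holds for every $t\in B$. Hence $\sup_{g\in N(\Q)\cap\Omega}\|J(g,z)\|<\infty$ for all $z\in O$ and all compact $\Omega$. The group $P(\R)$ is transitive on $D$, and $P(\Q)$ is dense in it. So $N(\Q)$ acts boundedly, by Lemma \ref{baire}. By Lemma \ref{montel}, the closure $\widehat N$ of $\iota(N(\Q))$ is a Lie group mapping onto $N(\R)$ with compact kernel.

Let $\widehat U$ be the closure of $\iota(U(\Q))$. Conjugation by $\iota(a_n)$ induces automorphisms of $\widehat U$ and of $\widehat N/\widehat U$. By density these are the $n^2$-th and the $n$-th power maps respectively. So both groups are torsion-free, and so is $\widehat N$. A torsion-free compact Lie group is trivial. Therefore $\widehat N\to N(\R)$ is an isomorphism.
\end{proof}

The last step follows the pattern of Steinberg's proof that conjugation relations among root subgroups define a central extension \cite{Steinberg}.

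\begin{proof}[Proof of Theorem \ref{thmnoncompact}]
Let $\mX$ be the $\Q$-variety of pairs $(P',g)$, where $P'$ is conjugate to $P$ and $g$ lies in the unipotent radical of $P'$. The relative root system of $G$ is of type $C$ or $BC$ \cite{BB}, so parabolic subgroups opposite to $P$ are conjugate to $P$. Let $P_1,P_2$ be opposite rational conjugates of $P$, with unipotent radicals $N_1,N_2$. The map
$$N_1\times N_2\to\mX,\qquad(g_1,g_2)\mapsto(g_1P_2g_1^{-1},\,g_1g_2g_1^{-1})$$
is a $\Q$-isomorphism onto the open set where $P'$ is opposite to $P_1$. As $G(\Q)$ is Zariski dense, these charts cover $\mX$.

By Lemma \ref{unip} for $P_1$ and $P_2$, the map $(P',g)\mapsto\iota(g)$ extends continuously from the rational points to the real points of each chart. By density the extensions agree on overlaps, so they define a continuous map $s:\mX(\R)\to L(E)$. For $\lambda\in L(E)$ with $\pi(\lambda)=\gamma$ we have
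$$\lambda\,s(P',g)\,\lambda^{-1}=s(\gamma P'\gamma^{-1},\gamma g\gamma^{-1}),$$
since this holds for $\lambda\in\iota(G(\Q))$ and rational $(P',g)$. In particular the kernel $C$ of $\pi:L(E)\to G(\R)$ commutes with the image of $s$.

Since $G$ is $\Q$-simple, the $G(\Q)$-conjugates of $\Lie N$ span $\fg$. A product of one-parameter subgroups in the image of $s$ therefore gives a continuous section of $\pi$ near the identity. So $\pi$ is surjective, $L(E)$ is locally homeomorphic to $G(\R)\times C$, and the group generated by the image of $s$ is transitive on $D$. An endomorphism of $E$ commuting with this group is determined by its value at $x$. Thus $C$ is a closed subgroup of the units of a finite-dimensional algebra. It follows that $L(E)$ is a Lie group, and Proposition \ref{lie} applies.
\end{proof}

\section{The classification}\label{classification}

In this section $G$ is again arbitrary, and we complete the proof of the main theorem.

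\begin{thm}\label{main}
The functor \eqref{functor} is an equivalence of tensor categories.
\end{thm}

\begin{lemma}\label{general}
Every Hecke bundle is homogeneous.
\end{lemma}
\begin{proof}
Write $G=\prod G_i$ with $G_i$ simple over $\Q$, and $D=\prod D_i$. The restriction of a Hecke bundle to a slice $D_i\times\{z'\}$ is a Hecke bundle for $G_i$. It is homogeneous by Theorem \ref{thmcompact} or Theorem \ref{thmnoncompact}. So the hypothesis of Lemma \ref{baire} holds with $\Delta=G_i(\Q)$, $H=G(\R)$ and $O=D$. Thus each $G_i(\Q)$ acts boundedly, and hence so does $G(\Q)$. Now apply Lemma \ref{montel} and Proposition \ref{lie}.
\end{proof}

Next we exclude fractional weights. This is closely related to the computation of the metaplectic kernel \cite{PR}, but we give a direct argument that works for all $G$.

Choose a maximal $\Q$-torus $T\subset G$ with $T(\R)$ compact, and take for $x$ its fixed point in $D$. We need the following consequence of the existence of canonical models, which is due to Shimura, Deligne, Borovoi and Milne \cite{Deligne, Milne83}.

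\begin{thm}\label{canonical}
There is a number field $F\subset\C$ with the following property. For every $\sigma\in\Aut(\C/F)$ there is a $\sigma$-linear automorphism of the scheme $S$ which fixes the image of $x$ and conjugates the action of $G(\Af)$ by an element of $T^{\rm ad}(\Af)$, where $T^{\rm ad}$ is the image of $T$ in the adjoint group.
\end{thm}
\begin{proof}
Realize $S$ as the connected component through $[x,1]$ of the Shimura variety of a reductive group with derived group $G$ (see \cite[2.1]{Deligne} and the appendix of \cite{Milne88}). Let $F$ be the reflex field of the special point $x$. The action of $\sigma$ defined by the canonical model commutes with the Hecke action. It sends $[x,1]$ to $[x,t_\sigma]$, where $t_\sigma$ is a finite adelic point of the centralizer of $T$. Compose this action with translation by $t_\sigma^{-1}$.
\end{proof}

Transporting a Hecke bundle $E$ by this automorphism, we obtain a Hecke bundle $E^\sigma$ and a $\sigma$-linear bijection $E_x\to E^\sigma_x$ which commutes with $T(\Q)$.

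\begin{lemma}\label{weights}
For every Hecke bundle $E$, the map $L(E)^0\to G(\R)$ is an isomorphism.
\end{lemma}
\begin{proof}
Let $\wt T_E$ be the preimage of $T(\R)$ in $L(E)^0$. As $T(\R)$ is a maximal torus of $K_\infty$, the map $\pi_1(T(\R))\to\pi_1(G(\R))$ is surjective. So $\wt T_E$ is a compact torus. Put $\Lambda_E=\iota^{-1}(L(E)^0)$, a subgroup of finite index in $G(\Q)$.

The kernel of $L(E)^0\to G(\R)$ is a central subgroup, of order $m$ say. It acts faithfully on $E_x$, because $L(E)^0$ is transitive on $D$. So it suffices to show that every weight $\lambda$ of $\wt T_E$ on $E_x$ factors through $T(\R)$. We have $\lambda^m=\chi$ for an algebraic character $\chi\in X^*(T)$, and we must prove that $\chi\in mX^*(T)$. Put $T_0=T(\Q)\cap\Lambda_E$ and $\psi=\lambda\circ\iota:T_0\to\C^\times$, so that $\psi^m=\chi$ on $T_0$. Enlarge $F$ so that it splits $T$.

We first show that the values of $\psi$ lie in a number field. For $\sigma\in\Aut(\C/F)$, the character $\kappa_\sigma=(\sigma\circ\psi)\psi^{-1}$ has order dividing $m$. The fibre at $x$ of the Hecke bundle $E'=E^\sigma\otimes E^\vee$ contains a non-zero vector on which $T_0$ acts by $\kappa_\sigma$. By Lemma \ref{general}, $E'$ is homogeneous. The group $\ker\kappa_\sigma\cap\Lambda_{E'}$ has finite index in $T(\Q)$. So it is dense in $T(\R)$, and its image in the torus $\wt T_{E'}$ is dense. Hence $\wt T_{E'}$ fixes our vector, and $\kappa_\sigma$ is trivial on $T_0\cap\Lambda_{E'}$.

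Now $G(\Q)$ has only countably many subgroups of finite index. Indeed, each of them contains the normal closure of an element that is non-central in every simple factor, and this normal closure has finite index by Theorem \ref{margulis}(ii). So there are only countably many characters $\kappa_\sigma$. But $\kappa_\sigma$ determines $\sigma$ on the algebraic extension $F(\psi(T_0))$ of $F$, and an infinite algebraic extension has uncountably many $F$-embeddings into $\C$. Therefore $\psi(T_0)$ lies in a finite Galois extension $F'$ of $\Q$ containing $F$.

For each prime $p$ which splits completely in $F'$, choose a prime $\fp$ above it. Define $\val_p:T(\Q)\to X_*(T)$ by
$$\langle\chi',\val_p\gamma\rangle=\ord_\fp\chi'(\gamma)\qquad(\chi'\in X^*(T)).$$
For any finite set of such primes, the product of the maps $\val_p$ is surjective. To see this, take the norm from $T(F')$ to $T(\Q)$ of $\nu(y)$, where $\nu\in X_*(T)$ and $y\in F'$ is a uniformizer at one $\fp$ and a unit at all other primes above the set. Since $T_0$ has finite index, it follows that $\val_p(T_0)=X_*(T)$ for all but finitely many such $p$. For $\gamma\in T_0$ we have
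$$\langle\chi,\val_p\gamma\rangle=m\ord_\fp\psi(\gamma)\in m\Z.$$
So $\chi\in mX^*(T)$.
\end{proof}

\begin{lemma}\label{algebraic}
A $G(\Q)$-invariant holomorphic section $s$ of a Hecke bundle is algebraic.
\end{lemma}
\begin{proof}
Suppose first that $G$ is $\Q$-simple. If $G\ne\SL_2$, then $Y_\Gamma^*\setminus Y_\Gamma$ is empty or has codimension at least two \cite{BB}. So $s$ extends to a holomorphic section of a reflexive algebraic extension of $E_\Gamma$ to the normal variety $Y_\Gamma^*$, and GAGA applies.

If $G=\SL_2$, use section \ref{cusp} at a given cusp. Here $W$ is the unit disc and $\phi_2^*s=s$. In a frame of the bundle $\ov E$ of Lemma \ref{extend}, there is a constant $b$ with $\|s(q^4)\|\le b\|s(q)\|$ for $0<|q|\le\frac12$. Hence $s$ grows at most like a power of $\log(1/|q|)$, and it extends to a holomorphic section of $\ov E$. So $s$ is meromorphic at every cusp, and therefore algebraic.

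In general $s$ is algebraic on every slice $Y_{\Gamma_i}\times\{y\}$ of $\prod Y_{\Gamma_i}$. Over a product of affine open sets we can embed the bundle in a trivial one. By induction it then suffices to show that a holomorphic function $f(y_1,y_2)$ on a product of two smooth connected affine varieties is regular if it is regular in each variable. By Baire's theorem, the functions $f(\cdot,y_2)$ lie in a fixed finite-dimensional space of regular functions for $y_2$ in some open ball. By analytic continuation this holds for all $y_2$. Their coordinates in a basis of that space are linear combinations of functions $f(y_1,\cdot)$, so they are regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Full faithfulness was shown in section \ref{auto}. Let $E$ be a Hecke bundle. By Lemmas \ref{general} and \ref{weights}, $L(E)=G(\R)\times C$ with $C$ finite, and $\iota$ induces a homomorphism $G(\Q)\to C$. Letting $\tau$ run over the irreducible representations of $C$, we have an isomorphism of $G(\Q)$-bundles
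$$\bigoplus_\tau\Hom_C(\tau,E)\otimes\tau\xrightarrow{\ \sim\ }E.$$
Each $\Hom_C(\tau,E)$ is a holomorphic bundle with a continuous action of $G(\R)$, so it underlies an automorphic vector bundle. This makes the left side a Hecke bundle in the image of \eqref{functor}. The isomorphism is an invariant holomorphic section of the bundle of homomorphisms between two Hecke bundles. So it is algebraic by Lemma \ref{algebraic}.
\end{proof}

\section{Hecke operators at a single prime}\label{primes}

Theorem \ref{thmcompact} requires equivariance at only two primes. We end by showing that it fails for one prime. The obstruction comes from the amalgam that underlies Ihara's lemma.

Let $G$ be the norm one group of an indefinite quaternion division algebra over $\Q$, with the integral structure given by a maximal order. Let $p$ be a prime at which the algebra splits, and put $\Lambda_p=G(\Z[1/p])$. Write $\omega^k$ for the automorphic line bundle of weight $k$, and $S_k(\Gamma)$ for its space of $\Gamma$-invariant holomorphic sections. We define homogeneity of $\Lambda_p$-bundles as in section \ref{prelim}.

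\begin{prop}
For every sufficiently large even $k$ there is an extension of $\Lambda_p$-bundles $0\to\omega^k\to E\to\Oo_D\to0$ which is not homogeneous.
\end{prop}
\begin{proof}
The action on the tree of $\SL_2(\Q_p)$ gives $\Lambda_p=\Gamma_0*_{\Gamma_1}\Gamma_0'$. Here $\Gamma_0$ and $\Gamma_0'$ are cocompact lattices, and $\Gamma_1$ has index $p+1$ in each of them \cite[Chapter II]{Serre}. The Mayer--Vietoris sequence gives an injection
$$S_k(\Gamma_1)\big/\big(S_k(\Gamma_0)+S_k(\Gamma_0')\big)\hookrightarrow H^1\big(\Lambda_p,H^0(D,\omega^k)\big).$$
Since $p+1>2$, the Riemann--Roch theorem shows that the left side is non-zero for large even $k$. A non-zero class defines an extension $E$ with no $\Lambda_p$-equivariant holomorphic splitting.

Suppose that $E$ is homogeneous. Then $L(E)$ preserves $\omega^k$, and it acts on $\omega^k$ and on $\Oo_D$ through $G(\R)$. The $\Lie P_x$-module $E_x$ has two weights, which differ by $k$, while the nilradical shifts weights by $2$. For $k>2$ this module therefore splits, and in only one way. So $E$ has a unique $L(E)^0$-equivariant holomorphic splitting. By uniqueness it is $L(E)$-equivariant, which is a contradiction.
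\end{proof}

\begin{rem}
For isotropic $G$, our argument uses all of $G(\Q)$, and it uses the algebraic structure in Lemma \ref{extend}. We do not know whether Theorem \ref{thmnoncompact} holds with finitely many primes, or for bundles that are only holomorphic.
\end{rem}

\end{document}
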